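\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bE}{\mathbb E}
\newcommand{\CC}{\mathcal C}
\newcommand{\MM}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\ent}{\operatorname{ent}}
\newcommand{\SRB}{\operatorname{SRB}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\D}{\mathrm d}

\begin{document}

\title[Piecewise expanding maps in infinite dimension]{Thermodynamic formalism for piecewise expanding maps in infinite dimension}
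\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $d\ge1$ and a finite-dimensional cube $M$, we consider translation invariant piecewise $\CC^2$ expanding maps of finite range on $M^{\bZ^d}$ (coupled map lattices). We do not assume weak coupling, strong expansion, or a Markov partition. We show that an open and dense set of these maps has SRB measures. More precisely, the space-time pressure of the geometric potential vanishes, its equilibrium states are exactly the invariant measures with finite relative entropy per site with respect to Lebesgue measure, and they attract the space-time averages of almost every configuration. The same holds for the diffusively coupled chain of tent maps in the whole expanding regime, outside a discrete set of slopes.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Thermodynamic Approach to Physical Measures}
For a piecewise smooth expanding map $T$, the thermodynamic formalism predicts three properties of the geometric potential $-\log|\det DT|$. Its pressure is zero. Its equilibrium states are the absolutely continuous invariant measures, or \emph{SRB measures}. These measures describe the orbit of Lebesgue almost every point. The obstacle to proving these properties is that the discontinuities may cut sets into small pieces faster than the dynamics expands them.

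\subsection{Finite-Dimensional Case}
On the interval, SRB measures always exist \cite{LY}. In dimension two they may fail to exist \cite{Ts,Bu2}, so an assumption is needed. One asks either that expansion dominates the local \emph{complexity} of the discontinuities, or that the discontinuities have \emph{small boundary pressure} \cite{Bu1,BS}. Baladi and Castorrini \cite{BC} use these notions to bound the essential spectral radius of weighted transfer operators and to prove a subadditive variational principle. Cowieson \cite{Co} showed that a suitable complexity condition holds on an open and dense set. Thus, in any finite dimension, most piecewise expanding maps have SRB measures, however weak their expansion is. The estimates behind these results depend on the dimension.

\subsection{Infinite-Dimensional Case}
The basic infinite-dimensional examples are \emph{coupled map lattices} \cite{Ka}, such as
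\begin{equation}\label{kaneko}
(Tx)_i=(1-\epsilon)f(x_i)+\frac\epsilon2\bigl(f(x_{i-1})+f(x_{i+1})\bigr),\qquad x\in[0,1]^{\bZ},
\end{equation}
where $f$ is a piecewise expanding interval map. The map \eqref{kaneko} is expanding as soon as $(1-2\epsilon)\inf|f'|>1$.

For weakly coupled smooth expanding maps, SRB measures were constructed in \cite{BuSi,BrK,BEIJK}. The variational principle and the entropy formula in that setting are in \cite{JP,Ji}, and large deviations are in \cite{BB}. These works rely on a Markov structure, which the coupling \eqref{kaneko} does not preserve in general. For piecewise expanding $f$, Keller and K\"unzle \cite{KK} proved existence, and Keller and Liverani \cite{KL1,KL2} proved uniqueness and exponential mixing. They need $\epsilon$ small, and either $\inf|f'|>2$ or a condition on the orbits of the turning points. (Blank \cite{Bl} showed that periodic turning points cause instabilities at arbitrarily weak coupling.) Their tool is a Lasota--Yorke inequality for measures of bounded variation. It also applies to stronger couplings when the local map has large slope \cite{BK,KL3,dM}.

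To our knowledge, every existence theorem in infinite volume assumes weak coupling, strong expansion, or a Markov structure (as in \cite{GM}). In particular, existence was not known for \eqref{kaneko} with a tent map $f$, beyond a perturbative range of $\epsilon$.

\subsection{Outline of the Results}
We extend Cowieson's theorem to infinite dimension: \emph{the three properties above hold for an open and dense set of piecewise expanding lattice maps} (Corollary~\ref{cor:main}).

The usual complexity counts the cylinders of $T^L$ which meet at a point. On a lattice this number is infinite, and it can be of order $2^{L^d}$ within the region that influences a single site. We replace it by the number $K_L$ of \emph{transversal families} into which the discontinuities in a space-time cube of side $L$ can be sorted.

The first main result, Theorem~\ref{thm:srb}, gives the three properties if $K_L/L$ is small enough for one value of $L$. It includes a form of small boundary pressure. Two entropy inequalities take the place of the Lasota--Yorke inequality. One bounds the relative entropy per site of a measure by the time it spends near the discontinuities. The other is a bound in the opposite direction, with a constant of order $K_L/L$. Deducing absolute continuity from the entropy formula is an idea which goes back to Ledrappier \cite{Le}.

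The second main result, Theorem~\ref{thm:gen}, shows that $K_L=1$ generically. As in \cite{Co}, this is a transversality statement. The new difficulty is translation invariance: a perturbation acts in the same way at all sites and times, so discontinuities cannot be moved one by one. We overcome this with a rescaling of derivatives which preserves orbits and separates the points of space-time. For $d=1$, a further counting argument allows us to keep the coupling fixed. This covers \eqref{kaneko} for generic $f$, and for tent maps outside a discrete set of slopes.

\subsection{Outline of the Paper}
Section~\ref{sec:setting} contains the definitions and the statements. In Section~\ref{sec:srb}, we prove Theorem~\ref{thm:srb} and a finite-volume version, Corollary~\ref{cor:finite}. The two entropy inequalities are in \S\ref{sec:ineq}. Section~\ref{sec:gen} contains the proof of Theorem~\ref{thm:gen} and does not depend on Section~\ref{sec:srb}.

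\section{Setting, Definitions, and Statement of Results}\label{sec:setting}

\subsection{Piecewise Expanding Lattice Maps}
Fix integers $d,b,m,r\ge1$. They are the dimension of the lattice, the dimension of a site, the number of discontinuities per site, and the range. Set
\[
M=[0,1]^b,\qquad X=M^{\bZ^d},\qquad \Lambda=\{-r,\dots,r\}^d,\qquad I=\{-1,1\}^m.
\]
The space $X$ carries the product topology, the product Lebesgue measure $\Leb$, and the translations $\tau^i$. We view it as a subset of $\ell^\infty=\ell^\infty(\bZ^d,\bR^b)$, whose norm is $\|\cdot\|$. We write $x_V$ for the restriction of $x$ to $V\subset\bZ^d$, and
\[
V_N=\{0,\dots,N-1\}^d,\qquad Q_N=V_N\times\{0,\dots,N-1\}.
\]

Our data are $\CC^2$ maps, with bounded first and second derivatives,
\[
u_k:(\bR^b)^\Lambda\to\bR\quad(1\le k\le m),\qquad F_a:(\bR^b)^\Lambda\to\bR^b\quad(a\in I^\Lambda).
\]
Each \emph{label field} $\eta\in I^{\bZ^d}$ defines a smooth branch
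\[
T_\eta:\ell^\infty\to\ell^\infty,\qquad (T_\eta x)_i=F_{\eta_{i+\Lambda}}(x_{i+\Lambda}).
\]
We say that $x$ is \emph{compatible} with $\eta$ if $x\in X$ and $\eta_{i,k}\,u_k(x_{i+\Lambda})\ge0$ for all $i$ and $k$.

\begin{definition}\label{def:map}
The data $(u,F)$ define a \emph{piecewise expanding lattice map} if $T_\eta x\in X$ whenever $x$ is compatible with $\eta$, and if there is $\lambda>1$ such that $DT_\eta(x)$ is invertible on $\ell^\infty$ with
\begin{equation}\label{exp}
\|DT_\eta(x)^{-1}\|\le1/\lambda,\qquad\forall\eta\in I^{\bZ^d},\ \forall x\in\ell^\infty.
\end{equation}
The map $T:X\to X$ is $Tx=T_{\eta(x)}x$, where $\eta(x)_{i,k}$ is the sign of $u_k(x_{i+\Lambda})$, and the sign of $0$ is $+1$. The set of these maps is given the topology of uniform $\CC^2$ convergence of the data.
\end{definition}

\begin{example}[Diffusive Coupling]\label{ex:diff}
Let $b=1$. Let $\phi=(\phi_j)_{j\in\Lambda}$ be a probability vector with $\phi_0>1/2$. Let $f:[0,1]\to[0,1]$ be piecewise $\CC^2$, with cut points $0<a_1<\dots<a_m<1$ and branches $f_0,\dots,f_m$, and assume $(2\phi_0-1)\inf|f'|>1$. Set
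\[
(Tx)_i=\sum_{j\in\Lambda}\phi_jf(x_{i+j}).
\]
We take $u_k(x)=x_0-a_k$, we extend each branch to $\bR$ keeping the lower bound on the slope, and we use the branch $f_l$ at sites whose label has $l$ entries equal to $+1$. Convolution by $\phi$ has an inverse of norm at most $1/(2\phi_0-1)$, so \eqref{exp} holds. The \emph{tent lattice} of slope $\beta\le2$ is the case $f(x)=\beta\min\{x,1-x\}$.
\end{example}

For a sequence $\omega=(\omega_s)_{s\ge0}$ of label fields, put $T^s_\omega=T_{\omega_{s-1}}\circ\dots\circ T_{\omega_0}$. Let $\Sigma$ be the set of those $\omega$ for which there is $x$ such that $T^s_\omega x$ is compatible with $\omega_s$ for all $s\ge0$. This point $x=\pi\omega$ is unique, since the inverse branches are contractions (see \S\ref{sec:tool}). The set of such pairs $(\omega,x)$ is compact, so $\Sigma$ is compact and $\pi:\Sigma\to X$ is continuous. The set $\Sigma$ is invariant under the translations $\tau^i$ and the time shift $\sigma$. The itinerary $\iota x=(\eta(T^sx))_{s\ge0}$ satisfies $\pi\iota x=x$ and $\iota T=\sigma\iota$. The \emph{boundary} is
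\[
\partial\Sigma=\{\omega\in\Sigma\mid u_k((\pi\omega)_\Lambda)=0\text{ for some }k\}.
\]

\subsection{Pressure, Jacobian per Site, and SRB Measures}
Let $\MM$ be the set of probability measures on $\Sigma$ which are invariant under $\sigma$ and all $\tau^i$. Let $h(\mu)$ be the entropy of $\mu\in\MM$ for this space-time action. For continuous $\psi:\Sigma\to\bR$, set $S_Q\psi=\sum_{(i,s)\in Q}\psi\circ\tau^i\sigma^s$. The \emph{pressure} of $\psi$ is
\[
P(\psi)=\lim_{n\to\infty}\frac{\log Z_n(\psi)}{n^{d+1}},\qquad Z_n(\psi)=\sum_{\mathcal O}\sup_{\mathcal O}e^{S_{Q_n}\psi},
\]
where $\mathcal O$ runs over the nonempty cylinders of $\Sigma$ based on $Q_n$. We use the following standard facts on subshifts \cite[Chapters 3 and 4]{Ke}. The entropy $h(\mu)$ is the infimum, over space-time boxes $Q$, of the Shannon entropy of $\omega_Q$ divided by $|Q|$. It is affine and upper semicontinuous in $\mu$, and
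\begin{equation}\label{vp}
P(\psi)=\max_{\mu\in\MM}\Bigl\{h(\mu)+\int\psi\,\D\mu\Bigr\},\qquad
h(\mu)=\inf_\psi\Bigl\{P(\psi)-\int\psi\,\D\mu\Bigr\}.
\end{equation}

If $\eta$ and $x$ are $N$-periodic in each direction, let $D_NT_\eta(x)$ be the restriction of $DT_\eta(x)$ to the finite-dimensional space of $N$-periodic vectors. By Lemma~\ref{lem:J}, there is a continuous function $J$ on $I^{\bZ^d}\times X$ such that, uniformly over $N$-periodic pairs,
\begin{equation}\label{defJ}
\log|\det D_NT_\eta(x)|=\sum_{i\in V_N}J(\tau^i\eta,\tau^ix)+o(N^d).
\end{equation}
We also write $J(\omega)=J(\omega_0,\pi\omega)$. Thus $-J$ is the geometric potential, and $\int J\,\D\mu$ is the rate of volume expansion per site. In Example~\ref{ex:diff}, one can take for $J$ the sum of $\log|f'(x_0)|$ and a constant.

\begin{definition}
The \emph{relative entropy per site} of a translation invariant probability measure $\nu$ on $X$ is
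\[
\ent(\nu)=\sup_{N\ge1}\frac1{N^d}\int_{M^{V_N}}\varrho_N\log\varrho_N\,\D x\in[0,\infty],
\]
where $\varrho_N$ is the density of the marginal of $\nu$ on $V_N$. We set $\ent(\nu)=\infty$ if some marginal has no density. An \emph{SRB measure} is a probability measure which is invariant under $T$ and all $\tau^i$ and has $\ent(\nu)<\infty$. Their set is denoted by $\SRB(T)$.
\end{definition}

The space-time invariant measures of bounded variation of \cite{KK,KL2} are SRB measures in this sense, see \cite{KL1}. Absolute continuity of the marginals alone is known to be too weak a requirement \cite{JJ}.

\subsection{SRB Measures as Equilibrium States (Theorem~\ref{thm:srb} and Corollary~\ref{cor:finite})}
For $e=(k,i,s)$ and a sequence $\omega$ of label fields, set
\[
g_e^\omega(x)=u_k\bigl((T^s_\omega x)_{i+\Lambda}\bigr).
\]
We call $s$ the \emph{time} of $e$. The function $g^\omega_e$ depends only on the coordinates of $x$ within distance $r(s+1)$ of $i$, and on finitely many entries of $\omega$. A \emph{hit} of $\omega\in\Sigma$ in $Q_L$ is a triple $e$ with $(i,s)\in Q_L$ and $g_e^\omega(\pi\omega)=0$. A set of hits is \emph{transversal} if the differentials $\D g^\omega_e(\pi\omega)$ are linearly independent.

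\begin{definition}[Transversal Complexity]
We let $K_L=K_L(T)$ be the least integer $K\ge1$ such that, for every $\omega\in\Sigma$, the hits of $\omega$ in $Q_L$ form a union of at most $K$ transversal sets. If there is no such integer, then $K_L=\infty$. We say that $T$ has \emph{small complexity} if, for some $L\ge1$ and some $\lambda$ satisfying \eqref{exp},
\begin{equation}\label{small}
(2r+1)^d\,K_L\log2<L\log\lambda.
\end{equation}
\end{definition}

Here is the first main result. It is proved in \S\ref{sec:proofsrb}.

\begin{thm}[SRB Measures and Variational Principle]\label{thm:srb}
Let $T$ be a piecewise expanding lattice map with small complexity. There are constants $c,C>0$ with the following properties.
\begin{enumerate}
\item[(i)] We have $P(-J)=0$, and the Ruelle inequality holds in the strong form
\begin{equation}\label{ruelle}
h(\mu)\le\int J\,\D\mu-c\,\mu(\partial\Sigma),\qquad\forall\mu\in\MM.
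\end{equation}
\item[(ii)] The map $\pi_*$ is a bijection from $\{\mu\in\MM\mid h(\mu)=\int J\,\D\mu\}$ onto $\SRB(T)$, with inverse $\iota_*$. In particular, $\SRB(T)$ is nonempty, compact, and convex. Each $\nu\in\SRB(T)$ satisfies $\ent(\nu)\le C$.
\item[(iii)] Let $\mathcal E_n(x)=n^{-d-1}\sum_{(i,s)\in Q_n}\delta_{\tau^iT^sx}$. For every weak neighbourhood $\mathcal V$ of $\SRB(T)$,
\[
\limsup_{n\to\infty}\frac1{n^{d+1}}\log\Leb\{x\mid\mathcal E_n(x)\notin\mathcal V\}<0.
\]
Hence, for $\Leb$-almost every $x$, all limit points of $\mathcal E_n(x)$ are SRB measures. So are all limit points of $\frac1n\sum_{s<n}T^s_*\Leb$.
\end{enumerate}
\end{thm}

On $N$-periodic configurations, $T$ is a piecewise expanding map in dimension $bN^d$. The same proof gives a bound for these maps whose constant does not depend on the dimension.

\begin{cor}[Finite Volume]\label{cor:finite}
Assume \eqref{small}. There is $C$ such that, for each $N\ge(2r+1)L$, the restriction of $T$ to $N$-periodic configurations has an invariant and translation invariant probability measure $\nu_N$ with a density $\varrho$ satisfying $\int\varrho\log\varrho\,\D x\le CN^d$. Every limit point of the sequence $\nu_N$ belongs to $\SRB(T)$.
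\end{cor}

\subsection{Genericity of Small Complexity (Theorem~\ref{thm:gen} and Corollary~\ref{cor:main})}
The second main result is proved in Section~\ref{sec:gen}.

\begin{thm}[Small Complexity is Generic]\label{thm:gen}\
\begin{enumerate}
\item[(i)] For all $d,b,m,r$, the maps with small complexity form an open and dense subset of the piecewise expanding lattice maps.
\item[(ii)] In Example~\ref{ex:diff}, let $d=1$ and fix $\phi$. Then $T$ has small complexity for an open and dense set of local maps $f$ with $(2\phi_0-1)\inf|f'|>1$.
\item[(iii)] Let $d=1$, fix $\phi$, and let $\beta_0>1/(2\phi_0-1)$. Then the tent lattice has small complexity for all but finitely many $\beta\in[\beta_0,2]$. The exceptions are algebraic over $\bQ(\phi)$.
\item[(iv)] For any $d$, the tent lattice has small complexity if $(2\phi_0-1)\beta>1$ and the nonzero numbers $\beta\phi_j$, $j\in\Lambda$, are algebraically independent over $\bQ$. This holds for Lebesgue almost every $(\beta,\phi)$ in the expanding regime.
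\end{enumerate}
\end{thm}

The two theorems together give the following statement.

\begin{cor}[Most Expanding Lattices Have SRB Measures]\label{cor:main}
The conclusions of Theorem~\ref{thm:srb} and Corollary~\ref{cor:finite} hold for an open and dense set of piecewise expanding lattice maps. For each $\epsilon\in[0,1/4)$, they hold for \eqref{kaneko} with the tent map of slope $\beta\in(1/(1-2\epsilon),2]$, except possibly for a set of slopes which can accumulate only at $1/(1-2\epsilon)$.
\end{cor}

We add some comments on these results.

\begin{remark}[Comparison with Bounded Variation]\label{rem:BV}
In Example~\ref{ex:diff}, the hits with a given time $s$ form a transversal set, because they concern distinct coordinates of $T^s_\omega x$ and $DT^s_\omega$ is invertible. Hence $K_L\le L$, and \eqref{small} is automatic for large $\lambda$. This is the regime reached, with better constants, by the method of \cite{KK,KL1}. Expansion close to $1$ requires $K_L/L$ to be small. This fails, for example, for an uncoupled map with a periodic cut point.
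\end{remark}

\begin{remark}[Comparison with Small Boundary Pressure]
Inequality \eqref{ruelle} is a space-time counterpart, for the geometric potential, of the small boundary pressure condition of \cite{BS,BC}. It plays the same role: it prevents equilibrium states from charging the discontinuities.
\end{remark}

\begin{remark}[Limits of the Results]
We do not claim uniqueness or mixing. Uniqueness cannot be expected beyond weak coupling, since there are phase transitions \cite{GM,BK}. We do not know whether the exceptional slopes in Corollary~\ref{cor:main} are needed. Nor do we know whether parts (ii) and (iii) of Theorem~\ref{thm:gen} hold for $d\ge2$. For a symmetric coupling with $d\ge2$, parts (i) and (iv) apply only after an arbitrarily small perturbation of the coupling.
\end{remark}

\section{Proof of Theorem~\ref{thm:srb} on SRB Measures}\label{sec:srb}

In this section, $C$ denotes constants which may depend on $T$ and $L$, but not on $\mu$, $n$, or $N$.

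\subsection{Toolbox. Inverse Branches and Entropy}\label{sec:tool}
By \eqref{exp} and Hadamard's global inverse function theorem, each $T_\eta$ is a diffeomorphism of $\ell^\infty$, and $T_\eta^{-1}$ is $(1/\lambda)$-Lipschitz. If $\eta$ is $N$-periodic, then $T_\eta^{-1}$ commutes with translations by $N\bZ^d$, so $T_\eta$ restricts to a diffeomorphism of the $N$-periodic vectors. Since $T_\eta(0)$ is bounded uniformly in $\eta$, there is a ball $B\supset X$ of $\ell^\infty$, centred at $0$, which every $T_\eta^{-1}$ maps into itself.

The inverse branches have infinite range. We control them with exponential weights, following Combes and Thomas \cite{CT}. Put $\|x\|_{(i)}=\sup_je^{-\kappa|j-i|}|x_j|$.

\begin{lemma}[Locality]\label{lem:loc}
There is $\kappa>0$ such that all the maps $DT_\eta(x)^{-1}$ and $T_\eta^{-1}$ are $1$-Lipschitz for each norm $\|\cdot\|_{(i)}$. If $\eta$ and $\eta'$ agree within distance $R$ of $i$, then
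\[
\|T_\eta^{-1}z-T_{\eta'}^{-1}z\|_{(i)}\le Ce^{-\kappa R},\qquad\forall z\in B.
\]
\end{lemma}

\begin{proof}
Let $A=DT_\eta(x)$, and let $\Theta$ be multiplication by $e^{-\kappa\min\{|j-i|,R'\}}$. As $A$ has range $r$ and bounded entries, $\|\Theta A\Theta^{-1}-A\|\le C\kappa$, which is at most $\lambda-1$ for small $\kappa$. By \eqref{exp}, we get $\|\Theta Av\|\ge\|\Theta v\|$. Letting $R'\to\infty$ gives the claim for $A^{-1}$, and integrating along segments gives it for $T_\eta^{-1}$. Finally, put $x=T_\eta^{-1}z\in B$. Then $\|x-T_{\eta'}^{-1}z\|_{(i)}\le\|T_{\eta'}x-T_\eta x\|_{(i)}$. The last vector is bounded and vanishes within distance $R-r$ of $i$.
\end{proof}

\begin{lemma}[Jacobian per Site]\label{lem:J}
There is a continuous function $J$ satisfying \eqref{defJ}. Moreover, for $N$-periodic $\eta$ and $N$-periodic $x,y\in\ell^\infty$,
\begin{equation}\label{dist}
\bigl|\log|\det D_NT_\eta(x)|-\log|\det D_NT_\eta(y)|\bigr|\le C\sum_{i\in V_N}|x_i-y_i|.
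\end{equation}
\end{lemma}

\begin{proof}
Write $z=(\eta,x)$, $A(z)=DT_\eta(x)$, and $A_N(z)=D_NT_\eta(x)$. The derivative of $\log|\det A_N|$ with respect to a component of $x_i$ is $\operatorname{tr}(A_N^{-1}\partial A_N)$. The matrix $\partial A_N$ has bounded rank and norm, and \eqref{dist} follows.

By Lemma~\ref{lem:loc}, $A(z)^{-1}$ is given by a matrix with $|A(z)^{-1}_{ij}|\le e^{-\kappa|i-j|}$. The same lemma and the identity
\[
A(z)^{-1}-A(z')^{-1}=A(z)^{-1}\bigl(A(z')-A(z)\bigr)A(z')^{-1}
\]
show that each entry is continuous on $I^{\bZ^d}\times X$.

Fix a constant configuration $o\in I^{\bZ^d}\times X$. Let $z^{<}$, respectively $z^{\le}$, agree with $z$ at the sites which are lexicographically $<0$, respectively $\le0$, and with $o$ elsewhere. The nonzero entries of $A(z^\le)-A(z^<)$ lie in a fixed finite set of rows and columns. Therefore
\[
J'(z)=\log\bigl|\det\bigl(1+A(z^<)^{-1}(A(z^\le)-A(z^<))\bigr)\bigr|
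\]
is given by a finite determinant. This determinant does not vanish, since $A(z^\le)$ is invertible. So $J'$ is continuous.

Let $z$ be $N$-periodic. Change $o$ into $z$ one site of $V_N$ at a time, periodically and in lexicographic order. The increment of $\log|\det A_N|$ at site $i$ is given by the formula above, with $A_N$ in place of $A$. It is bounded above, and also below, as one sees by exchanging the two configurations. The entries of $A_N^{-1}$ are the sums $\sum_{l\in\bZ^d}A^{-1}_{j,j'+Nl}$. Hence the difference between the increment and $J'(\tau^iz)$ tends to $0$, uniformly, as $\dist(i,V_N^c)\to\infty$.

Finally, $A(o)$ is an invertible convolution operator, so its Fourier symbol is invertible everywhere. Thus $N^{-d}\log|\det A_N(o)|$ is a Riemann sum of a continuous function, and has a limit $J_o$. Take $J=J_o+J'$.
\end{proof}

We write $H$ for the Shannon entropy of a discrete random variable, and for the differential entropy $-\int\varrho\log\varrho$ of a bounded random vector $Y$ with density $\varrho$. If $Y$ has no density, $H(Y)=-\infty$. Differential entropy is concave in the law of $Y$, and upper semicontinuous on laws carried by a fixed compact set. By Jensen's inequality,
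\begin{equation}\label{gibbs}
\bE\log G(Y)\le-H(Y)+\log\int G\,\D x,\qquad G\ge0.
\end{equation}
If $Y$ is a random $N$-periodic configuration, $H(Y)$ means $H(Y_{V_N})$. For a cube $V$ of side at most $N$, Shearer's inequality reads
\begin{equation}\label{shearer}
\sum_{i\in V_N}H(Y_{i+V})\ge|V|\,H(Y).
\end{equation}
(Order the sites modulo $N$. By the chain rule, $H(Y_{i+V})\ge\sum_{j\in i+V}H(Y_j\mid Y_{<j})$, and each $j$ lies in exactly $|V|$ of the cubes.)

\subsection{Two Entropy Inequalities}\label{sec:ineq}
For $\mu\in\MM$ and $n\ge1$, set $w_n(t)=\min\{\log^+(1/|t|),\,n\log\lambda\}$ and
\[
\Delta(\mu)=\int J\,\D\mu-h(\mu),\qquad
B_n(\mu)=\sum_{k=1}^m\int w_n\bigl(u_k((\pi\omega)_\Lambda)\bigr)\,\D\mu(\omega).
\]
The quantity $B_n(\mu)$ measures how much $\mu$ concentrates near the discontinuities, down to scale $\lambda^{-n}$. Put $\rho_1=\log2/\log\lambda$.

The first inequality does not use small complexity. It smooths $\pi_*\mu$ at scale $\lambda^{-n}$, by pulling back Lebesgue measure along a random itinerary.

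\begin{prop}[Bounding the Relative Entropy]\label{prop:one}
For each $\mu\in\MM$ and $n\ge1$, there is a random pair $(\omega,y)\in\Sigma\times B$ such that $\omega$ has law $\mu$,
\begin{equation}\label{close}
\|y-\pi\omega\|\le C\lambda^{-n}\quad\text{almost surely},
\end{equation}
and, for every cube $V\subset\bZ^d$,
\begin{equation}\label{one}
-\frac{H(y_V)}{|V|}\le n\Delta(\mu)+\rho_1B_n(\mu)+C.
\end{equation}
\end{prop}

\begin{proof}
We fix $n$ and let $N\to\infty$. The terms $o(1)$ refer to this limit.

Let $\omega$ have law $\mu$, and put $x_s=\pi\sigma^s\omega$. For $0\le s<n$, let $\bar\omega_s$ be the $N$-periodic label field which agrees with $\omega_s$ on $V_N$, and write $\bar\omega=(\bar\omega_0,\dots,\bar\omega_{n-1})$. Let $y_n$ be $N$-periodic, uniformly distributed in $M^{V_N}$, and independent of $\omega$. Define
\[
y_s=T_{\bar\omega_s}^{-1}y_{s+1}\in B,\qquad s=n-1,\dots,0.
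\]
Define $y'_s$ in the same way from $y_n$, with $\omega_s$ in place of $\bar\omega_s$. Then $\|y'_s-x_s\|\le C\lambda^{s-n}$. Lemma~\ref{lem:loc} gives $\|y_s-y_s'\|_{(i)}\le Cne^{-\kappa\dist(i,V_N^c)}$. Hence, for all $i\in V_N$ outside a deterministic set of $o(N^d)$ sites,
\begin{equation}\label{shadow}
|(y_s-x_s)_{i+\Lambda}|\le C\lambda^{s-n},\qquad0\le s\le n.
\end{equation}
We call these sites inner.

Computing the mutual information of $y_0$ and $\bar\omega$ in two ways, we find
\begin{equation}\label{three}
-H(y_0)=-H(y_0\mid\bar\omega)-H(\bar\omega)+H(\bar\omega\mid y_0).
\end{equation}
We estimate the three terms in turn.

Given $\bar\omega$, the density of $y_0$ on its support is $\prod_{s<n}|\det D_NT_{\bar\omega_s}(y_s)|$. By \eqref{dist} and \eqref{shadow}, replacing each $y_s$ by the periodic extension of $(x_s)_{V_N}$ changes the logarithm of this product by at most $N^d(C+o(1))$. By \eqref{defJ}, the continuity of $J$, and the invariance of $\mu$,
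\[
-H(y_0\mid\bar\omega)\le N^d\Bigl(n\int J\,\D\mu+C+o(1)\Bigr).
\]

Next, $H(\bar\omega)\ge nN^dh(\mu)$, because $h(\mu)$ is an infimum over boxes.

For the last term, note that $y_s$ is a function of $y_0,\bar\omega_0,\dots,\bar\omega_{s-1}$. So
\[
H(\bar\omega\mid y_0)\le\sum_{s<n}\sum_{i\in V_N}\sum_{k=1}^mH\bigl((\omega_s)_{i,k}\mid y_s\bigr).
\]
At an inner site, $u_k((y_s)_{i+\Lambda})$ and $u_k((x_s)_{i+\Lambda})$ differ by at most $\delta_s=C\lambda^{s-n}$. If the first number has modulus greater than $\delta_s$, then its sign is $(\omega_s)_{i,k}$. Therefore
\[
H\bigl((\omega_s)_{i,k}\mid y_s\bigr)\le\log2\cdot\mu\bigl\{|u_k((\pi\omega)_\Lambda)|\le2\delta_s\bigr\}.
\]
For any real $t$, the number of $s\in\{0,\dots,n-1\}$ with $|t|\le2\delta_s$ is at most $w_n(t)/\log\lambda+C$. This gives $H(\bar\omega\mid y_0)\le N^d(\rho_1B_n(\mu)+C+o(1))$.

Inserting the three bounds in \eqref{three}, we obtain
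\[
-N^{-d}H(y_0)\le n\Delta(\mu)+\rho_1B_n(\mu)+C+o(1).
\]
Now choose $i$ uniformly in $V_N$, independently of everything else, and consider the pair $(\tau^i\omega,\tau^iy_0)$. Its first component has law $\mu$. By concavity and \eqref{shearer}, its second component satisfies \eqref{one} up to $o(1)$. The space $\Sigma\times B$ is compact in the product topology, so we can take a limit in law $(\omega,y)$ along a sequence $N\to\infty$. Then \eqref{one} follows from upper semicontinuity, and \eqref{close} from \eqref{shadow}.
\end{proof}

The second inequality says that concentration near transversal discontinuities costs relative entropy. Let
\[
W=\{-rL,\dots,(r+1)L-1\}^d,\qquad\text{so that }|W|=(2r+1)^dL^d.
\]

\begin{prop}[Bounding the Concentration]\label{prop:two}
Assume \eqref{small}. There are $\rho_2>\rho_1$ and $n_0$ such that, for all $\mu\in\MM$, all $n\ge n_0$, and every pair $(\omega,y)$ in which $\omega$ has law $\mu$ and \eqref{close} holds,
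\begin{equation}\label{two}
\rho_2B_n(\mu)\le-\frac{H(y_W)}{|W|}+C.
\end{equation}
\end{prop}

\begin{proof}
Write $K=K_L$. By \eqref{small}, we can choose $\gamma\in(0,1)$ such that
\[
\rho_2=\frac{\gamma L}{(2r+1)^dK}>\rho_1.
\]
Let $e$ run over all triples $(k,i,s)$ with $(i,s)\in Q_L$. The functions $g_e^\omega$ depend only on $x_W$. Set
\[
G^\omega=\prod_e\max\{1,|g_e^\omega|^{-1}\}^{\gamma/K}.
\]
We claim that $G^\omega$ is integrable near $(\pi\omega)_W$. The factors for which $e$ is not a hit are bounded near this point. The hits can be partitioned into at most $K$ transversal sets $S$. For each of them, $(g_e^\omega)_{e\in S}$ is part of a system of local coordinates, so $\prod_{e\in S}|g_e^\omega|^{-\gamma}$ is locally integrable. H\"older's inequality gives the claim.

The function $G^\omega$ is locally constant in $\omega$, the map $\pi$ is continuous, and $\Sigma$ is compact. Summing finitely many functions $G^\omega$, each restricted to a ball on which it is integrable, we find $\delta>0$ and one integrable function $G\ge0$ with the following property: for every $\omega\in\Sigma$, we have $G\ge G^\omega$ on the ball of radius $\delta$ around $(\pi\omega)_W$.

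If $n_0$ is large, \eqref{close} implies that $y_W$ lies in this ball. It also implies $|g_e^\omega(y)-g_e^\omega(\pi\omega)|\le C\lambda^{-n}$. Hence
\[
\log G(y_W)\ge\frac\gamma K\sum_ew_n\bigl(g_e^\omega(\pi\omega)\bigr)-C.
\]
By invariance of $\mu$, the sum has expectation $L^{d+1}B_n(\mu)$. Apply \eqref{gibbs} and divide by $|W|$.
\end{proof}

The two propositions give the key estimate
\begin{equation}\label{key}
(\rho_2-\rho_1)B_n(\mu)\le n\Delta(\mu)+C,\qquad\forall\mu\in\MM,\ \forall n\ge n_0.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:srb} and Corollary~\ref{cor:finite}}\label{sec:proofsrb}

\begin{proof}[Proof of Theorem~\ref{thm:srb}]
Steps I and II use \eqref{key}. Steps III to V follow the classical route from a volume estimate to large deviations, see \cite{BR,Yo} and, for lattices, \cite{BB}.

\smallskip
\emph{Step I: The Ruelle inequality.} We have $B_n(\mu)\ge n\log\lambda\cdot\mu(\partial\Sigma)$. Dividing \eqref{key} by $n$ and letting $n\to\infty$ gives \eqref{ruelle}, with $c=(\rho_2-\rho_1)\log\lambda$. By \eqref{vp}, $P(-J)\le0$.

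\smallskip
\emph{Step II: Equality implies the SRB property.} Let $\Delta(\mu)=0$. By \eqref{key}, $B_n(\mu)\le C$ for $n\ge n_0$. So the pair given by Proposition~\ref{prop:one} satisfies $-H(y_V)\le C|V|$ for every cube $V$. By \eqref{close}, the law of $y$ tends to $\nu=\pi_*\mu$ as $n\to\infty$. Upper semicontinuity gives $\ent(\nu)\le C$. By \eqref{ruelle}, $\mu(\partial\Sigma)=0$, so that $\iota\pi\omega=\omega$ and $\pi\sigma\omega=T\pi\omega$ for $\mu$-almost every $\omega$. Thus $\nu\in\SRB(T)$ and $\iota_*\nu=\mu$.

\smallskip
\emph{Step III: A volume estimate.} We show that, for continuous $\psi:\Sigma\to\bR$,
\begin{equation}\label{volume}
\limsup_{n\to\infty}\frac1{n^{d+1}}\log\int e^{(S_{Q_n}\psi)\circ\iota}\,\D\Leb\le P(\psi-J).
\end{equation}
By approximation, we may assume that $\psi$ depends on finitely many entries of $\omega$. Since $T$ has finite range, there is an odd integer $q$ such that $(S_{Q_n}\psi)\circ\iota$ depends only on the coordinates in the cube $U$ of side $N=qn$ concentric with $V_n$. We may therefore integrate over $N$-periodic configurations.

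Partition these configurations according to their itinerary on $Q=U\times\{0,\dots,n-1\}$. On each element $O$ of the partition, $T^n$ agrees with one diffeomorphism $T^n_\omega$, and maps $O$ into $M^U$, which has volume $1$. So $\int_O|\det D_NT^n_\omega|\,\D x\le1$. By \eqref{defJ},
\[
\int_Oe^{(S_{Q_n}\psi)\circ\iota}\,\D x\le\sup_{\iota(O)}\exp\bigl(S_{Q_n}\psi-S_QJ+o(n^{d+1})\bigr).
\]
The box $Q$ is a disjoint union of $Q_n$ and $q^d-1$ of its translates. Summing over $O$, we bound the integral in \eqref{volume} by
\[
e^{o(n^{d+1})}\,Z_n(\psi-J)\,Z_n(-J)^{q^d-1}.
\]
As $P(-J)\le0$, this proves \eqref{volume}.

Taking $\psi=0$ gives $P(-J)\ge0$, which completes the proof of (i). By \eqref{vp}, the set $\{\mu\in\MM\mid\Delta(\mu)=0\}$ is nonempty. It is compact and convex, since $h$ is upper semicontinuous and affine.

\smallskip
\emph{Step IV: The SRB property implies equality.} Let $\nu\in\SRB(T)$ and $\mu=\iota_*\nu\in\MM$, so that $\pi_*\mu=\nu$. For $\psi$ and $U$ as in Step III, inequality \eqref{gibbs} gives
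\[
n^{d+1}\int\psi\,\D\mu\le|U|\ent(\nu)+\log\int e^{(S_{Q_n}\psi)\circ\iota}\,\D\Leb.
\]
Since $|U|=(qn)^d$, we get $\int\psi\,\D\mu\le P(\psi-J)$. This extends to all continuous $\psi$. The second formula in \eqref{vp} gives $h(\mu)\ge\int J\,\D\mu$, so $\Delta(\mu)=0$. With Steps II and III, this proves (ii).

\smallskip
\emph{Step V: Large deviations.} We may take $\mathcal V$ open. Let $\mathcal K$ be the compact set of all probability measures $\mu$ on $\Sigma$ with $\pi_*\mu\notin\mathcal V$. For each $\mu\in\mathcal K$, there is a continuous $\psi$ with $\int\psi\,\D\mu>P(\psi-J)$. Indeed, if $\mu\notin\MM$, we take a coboundary with positive integral. If $\mu\in\MM$, then $\Delta(\mu)>0$ by (i) and (ii), and we use \eqref{vp}.

By compactness, there are $\delta>0$ and finitely many functions $\psi_l$ such that each $\mu\in\mathcal K$ satisfies $\int\psi_l\,\D\mu>P(\psi_l-J)+\delta$ for some $l$. If $\mathcal E_n(x)\notin\mathcal V$, then the empirical measure of $\iota x$ over $Q_n$ lies in $\mathcal K$. By Chebyshev's inequality and \eqref{volume}, the set of such $x$ has measure at most $\exp(-(\delta-o(1))n^{d+1})$.

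The almost sure statement follows from the Borel--Cantelli lemma. The last statement follows from it, because $\frac1n\sum_{s<n}T_*^s\Leb=\int\mathcal E_n\,\D\Leb$ and $\SRB(T)$ is compact and convex.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
The $N$-periodic elements of $\Sigma$ form a one-sided subshift $(\Sigma_N,\sigma)$ on a finite alphabet. Put $J_N(\omega)=\log|\det D_NT_{\omega_0}(\pi\omega)|$. The partition by itineraries of length $n$ covers $M^{V_N}$, and each element $O$ has volume at most $\sup_O|\det D_NT^n_\omega|^{-1}$. So $-J_N$ has nonnegative pressure on $\Sigma_N$. Take an equilibrium state and average it over translations. We get $\mu\in\MM$, carried by $\Sigma_N$, with
\[
\Delta_N:=N^{-d}\Bigl(\int J_N\,\D\mu-h_\mu(\sigma)\Bigr)\le0.
\]
Apply the proof of Proposition~\ref{prop:one} to $\mu$ with this fixed $N$. Now $\bar\omega_s=\omega_s$, so every site is inner and there is no term $o(1)$. We obtain \eqref{close}, and \eqref{one} with $\Delta_N$ in place of $\Delta(\mu)$, for all cubes of side at most $N$. These include $W$ and $V_N$. Proposition~\ref{prop:two} then gives $B_n(\mu)\le C$ for all $n\ge n_0$, and hence $\mu(\partial\Sigma)=0$. As in Step II, $\nu_N=\pi_*\mu$ is $T$-invariant and satisfies the required bound.

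Let $\nu$ be a limit point of the $\nu_N$. By \eqref{shearer} and upper semicontinuity, $\ent(\nu)\le C$. Since $K_L<\infty$, the differential of $u_k$ does not vanish on $\{u_k=0\}\cap M^\Lambda$, so this set has zero Lebesgue measure. Hence $T$ is continuous $\nu$-almost everywhere, and $\nu$ is $T$-invariant.
\end{proof}

\section{Proof of Theorem~\ref{thm:gen} on Generic Complexity}\label{sec:gen}

We prove part (i) in \S\ref{sec:rescale}. In \S\ref{sec:chain}, we show that a weaker form of transversality suffices when $d=1$, and we deduce part (ii). Tent maps are treated in \S\ref{sec:tent}.

Given $L$, a \emph{pattern} consists of a nonempty set $S$ of triples $e=(k,i,s)$ with $(i,s)\in Q_L$, together with values for the labels on which the functions $g_e^\omega$, $e\in S$, depend. There are finitely many patterns. Once a pattern is fixed, we write $g_e$ for $g_e^\omega$.

\subsection{Transversality by Rescaling}\label{sec:rescale}

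\begin{lemma}\label{lem:open}
Small complexity is an open condition.
\end{lemma}

\begin{proof}
The best constant $\lambda$ in \eqref{exp} depends continuously on the data. So it suffices to show that $K_L(T')\le K_L(T)$ for $T'$ near $T$. If not, there are $T_l\to T$ and $\omega^l\in\Sigma(T_l)$ whose hits in $Q_L$ are not a union of $K_L(T)$ transversal sets. Along a subsequence, the $\omega^l$ and their orbits converge to some $\omega\in\Sigma(T)$ and its orbit. For large $l$, every hit of $\omega^l$ in $Q_L$ is a hit of $\omega$, and the differentials converge. Since linear independence is an open condition, we have a contradiction.
\end{proof}

Fix $L$. Let $\PP$ be the complex vector space of data $p=(u,F)$ whose components are polynomials of degree at most $\ell$. For a fixed pattern, each $g_e=g_e(p,x)$ is a polynomial in $p$ and in finitely many complex coordinates $x$. To compute all the $g_e(p,x)$, one evaluates the data on a finite set $\mathcal Z(p,x)\subset(\bC^b)^\Lambda$, whose cardinality is bounded in terms of $L$, $r$, and $d$. We take $\ell$ so large that values and first derivatives can be prescribed freely on any set of this cardinality.

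\begin{prop}\label{prop:trans}
For each pattern, there is a proper algebraic subset of $\PP$ outside of which the following holds: whenever $g_e(p,x)=0$ for all $e\in S$, the differentials $\D_xg_e(p,x)$, $e\in S$, are linearly independent.
\end{prop}

\begin{proof}
Consider the quasi-affine variety
\[
Z=\Bigl\{(p,x,c)\ \Big|\ c\in\bC^S\setminus\{0\},\quad g_e(p,x)=0\ \ \forall e\in S,\quad\sum_{e\in S}c_e\,\D_xg_e(p,x)=0\Bigr\}.
\]
We must show that its projection to $\PP$ is not Zariski dense. Suppose it is. Then some irreducible component dominates $\PP$. By generic smoothness \cite[Lemma~III.10.5]{Ha}, this component has a nonempty smooth Zariski open subset $Z_0$ on which the projection is a submersion. Removing the other components, we may assume that $Z_0$ is open in $Z$.

Fix $k$, and let $S_k$ be the set of triples in $S$ with first entry $k$. Adding a constant to $u_k$ adds that constant to $g_e$ for $e\in S_k$. It leaves the other $g_e$ unchanged, since the labels are fixed. Lift this direction in $\PP$ to a tangent vector of $Z_0$, with $x$-component $\dot x$. Differentiating $g_e=0$, we get $\mathbf 1_{S_k}(e)+\D_xg_e\cdot\dot x=0$. Multiplying by $c_e$ and summing gives
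\begin{equation}\label{sumzero}
\sum_{e\in S_k}c_e=0\qquad\text{at every point of }Z_0.
\end{equation}

We now deform a point $(p,x,c)\in Z_0$ inside $Z$. For $t\in\bC^*$ and $\alpha\in(\bC^*)^d$, write $\alpha^j=\alpha_1^{j_1}\cdots\alpha_d^{j_d}$. By interpolation, there is $p^{t,\alpha}\in\PP$, continuous in $(t,\alpha)$ and equal to $p$ at $(1,\mathbf 1)$, which has the same values as $p$ on $\mathcal Z(p,x)$, and whose derivatives on this set are
\begin{equation}\label{rescale}
\partial_jF_a^{t,\alpha}=t\alpha^j\,\partial_jF_a,\qquad\partial_ju_k^{t,\alpha}=\alpha^j\,\partial_ju_k,\qquad j\in\Lambda,
\end{equation}
for all $a$ and $k$. The values $g_e$ at $x$ are unchanged. By the chain rule, for $e=(k,i,s)$ and every site $j$,
\[
\partial_{x_j}g_e(p^{t,\alpha},x)=t^s\alpha^{j-i}\,\partial_{x_j}g_e(p,x).
\]
Set $c_e^{t,\alpha}=t^{-s}\alpha^ic_e$. Then $(p^{t,\alpha},x,c^{t,\alpha})\in Z$, and this point lies in $Z_0$ for $(t,\alpha)$ near $(1,\mathbf 1)$. By \eqref{sumzero}, the Laurent polynomial
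\[
\sum_{e=(k,i,s)\in S_k}c_e\,t^{-s}\alpha^i
\]
vanishes on an open set, for each $k$. Its monomials are distinct, so $c=0$. This contradicts the definition of $Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gen}(i)]
By Lemma~\ref{lem:open}, only density remains. Given $T$, choose $L$ with $L\log\lambda>(2r+1)^d\log2$. This inequality persists near $T$. So it suffices to approximate $T$ by maps with $K_L=1$.

First compose each $F_a$ with a slight contraction towards the centre of $M$. Then the coordinates of $T_\eta x$ lie in a compact subset of the interior of $M$ for all compatible pairs. By compactness, all nearby data then satisfy Definition~\ref{def:map}.

Next, approximate the data by real polynomials $p$ in the $\CC^2$ norm on a compact neighbourhood of $M^\Lambda$, and take $\ell$ large enough that $p\in\PP$. The real points of a proper algebraic subset of $\PP$ are nowhere dense among all real points. So we can choose $p$ outside the sets given by Proposition~\ref{prop:trans} for all patterns. Using a fixed cutoff function, we obtain nearby data which agree with $p$ near $M^\Lambda$. The orbits which define $\Sigma$ stay in $X$, so $K_L$ depends only on the data near $M^\Lambda$. Hence $K_L=1$ for the new map.
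\end{proof}

\subsection{Chains with a Fixed Coupling}\label{sec:chain}
In Example~\ref{ex:diff} with $\phi$ fixed, the rescaling \eqref{rescale} is available only for $\alpha=\mathbf 1$. It then separates times but not sites. This leads to the following property.

\begin{definition}
The map $T$ is \emph{$L$-triangular} if, for every $\omega\in\Sigma$ and every hit $e$ of $\omega$ in $Q_L$, the differential $\D g_e^\omega(\pi\omega)$ is not in the span of the differentials of the hits in $Q_L$ with strictly smaller time.
\end{definition}

If $T$ is not $L$-triangular, there is a pattern in which $S$ has a unique element $e_*$ of largest time $s_*$, and there are $x$ and $c$, such that
\begin{equation}\label{bad}
g_e(x)=0\quad\forall e\in S,\qquad\sum_{e\in S}c_e\,\D g_e(x)=0,\qquad c_{e_*}\ne0.
\end{equation}

\begin{prop}\label{prop:chain}
In Example~\ref{ex:diff} with $d=1$, every $L$-triangular map with $L\ge2$ satisfies
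\[
K_L\le C_r\,L/\sqrt{\log L},
\]
where $C_r$ depends only on $r$.
\end{prop}

\begin{proof}
Since $K_L\le L$ by Remark~\ref{rem:BV}, we may assume that $L$ is large. Fix $\omega\in\Sigma$. The cut points are distinct, so we can identify the set of hits in $Q_L$ with a subset $S$ of $Q_L$. We first show that
\begin{equation}\label{sparse}
|S|\le C_r\,L^2/\log L.
\end{equation}

Fix $s_0\in\{0,\dots,L-1\}$. For a hit $(i,s)$ with $s\ge s_0$, the differential factors through the invertible operator $DT^{s_0}_\omega(\pi\omega)$. The other factor is a linear form which involves only the sites within distance $r(s-s_0)$ of $i$. These forms satisfy the same linear relations as the differentials.

Call $l$ a scale if $8r\le2^l\le\sqrt L$. Let $q$ be the number of scales, which is of order $\log L$, and let $l_1$ be the largest one. Fix an origin $i_0\in\{0,\dots,2^{l_1}-1\}$. Consider the dyadic intervals $A=i_0+[2^lv,2^l(v+1))$, where $l$ is a scale and $v\in\bZ$. To each of them attach the rectangle
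\[
R_A=\Bigl\{(i,s)\ \Big|\ i\text{ lies in the middle half of }A,\quad\frac{|A|}{8r}<s-s_0\le\frac{|A|}{4r}\Bigr\}.
\]
These rectangles are disjoint, and the forms of the hits in $R_A$ involve only sites of $A$. In each $R_A$, select one hit for each time at which there is one.

The hits selected in $R_A$ and in the rectangles of the dyadic subintervals of $A$ form a transversal set. This follows by induction on the scale. The two halves of $A$ give transversal sets whose forms involve disjoint sets of sites, so their union is transversal. The hits selected in $R_A$ come later than all of these, and at distinct times. By triangularity, we can add them one at a time.

The intervals of scale $l_1$ are disjoint, so the set of all selected hits is transversal. Its forms involve at most $2L$ sites. At least $|S\cap R_A|/|A|$ hits were selected in $R_A$. Therefore
\[
\sum_A\frac{|S\cap R_A|}{|A|}\le2L.
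\]
Average this inequality over $i_0$ and sum it over $s_0$. Consider a hit $(i,s)$ with $s\ge\sqrt L$, and a scale $l$. For half of the origins, $i$ lies in the middle half of its interval of length $2^l$. At least $2^l/(16r)$ values of $s_0$ satisfy the condition on $s-s_0$. So this hit contributes at least $1/(32r)$ for each scale. We get $|S|\le64rL^2/q+2L^{3/2}$, which proves \eqref{sparse}.

There are at most $\sqrt{|S|}$ times which carry more than $\sqrt{|S|}$ hits. The hits at each such time form a transversal set, by Remark~\ref{rem:BV}. The remaining hits can be partitioned into at most $\sqrt{|S|}$ sets with at most one hit per time. These sets are transversal by triangularity. So $S$ is a union of at most $2\sqrt{|S|}$ transversal sets, and \eqref{sparse} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gen}(ii)]
By Lemma~\ref{lem:open} and Proposition~\ref{prop:chain}, it suffices to show that $L$-triangular maps are dense for each $L$.

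Let $\PP$ now be the complex vector space of cut points $a_1,\dots,a_m$ and polynomial branches $f_0,\dots,f_m$ of degree at most $\ell$. For a pattern with a unique latest element $e_*$, let $Z$ be the variety of solutions $(p,x,c)$ of \eqref{bad}. Suppose that its projection to $\PP$ is Zariski dense, and choose $Z_0$ as in the proof of Proposition~\ref{prop:trans}. Varying $a_k$ gives \eqref{sumzero}. Multiply the derivatives of the branches by $t$ at the finitely many points where they are evaluated, keeping their values. This realises \eqref{rescale} with $\alpha=\mathbf 1$. As before, $\sum_{e\in S_k}c_et^{-s}$ vanishes identically for each $k$. For the index $k$ of $e_*$, the coefficient of $t^{-s_*}$ is $c_{e_*}\ne0$, a contradiction.

So, outside a proper algebraic subset of $\PP$, no pattern admits a solution of \eqref{bad}. We conclude by approximation, as in the proof of part (i).
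\end{proof}

\subsection{Tent Maps}\label{sec:tent}

\begin{proof}[Proof of Theorem~\ref{thm:gen}(iii) and (iv)]
Put $\theta_j=\beta\phi_j$. Here $m=1$, and $(T_\eta x)_i=\sum_j\theta_j\tilde x_{i+j}$, where $\tilde x_j$ equals $x_j$ or $1-x_j$ according to the label. We let $\theta$ vary among all vectors with the same support as $\phi$. For a fixed pattern and $e=(1,i,s)$,
\[
g_e(x)=\xi_e^\theta(x)+\zeta_e(\theta)-\tfrac12.
\]
Here $\xi_e^\theta$ is a linear form whose coefficients are integer polynomials in $\theta$, and $\zeta_e$ is an integer polynomial without constant term.

Let $\theta^{t,\alpha}_j=t\alpha^j\theta_j$. Replacing $\theta$ by $\theta^{t,\alpha}$ multiplies the coefficient of $x_j$ in $\xi_e^\theta$ by $t^s\alpha^{j-i}$. Suppose that $\sum_ec_e\xi_e^\theta=0$ with $c\ne0$. Then the numbers $c_et^{-s}\alpha^i$ give a relation between the forms for $\theta^{t,\alpha}$. So the system $g_e=0$, $e\in S$, can be solved for $\theta^{t,\alpha}$ only if
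\[
R(t,\alpha):=\sum_{e\in S}c_e\,t^{-s}\alpha^i\bigl(\zeta_e(\theta^{t,\alpha})-\tfrac12\bigr)=0.
\]
Let $s_*$ be the largest time of an $e$ with $c_e\ne0$. Since $\zeta_e(\theta^{t,\alpha})$ is divisible by $t$, the coefficient of $t^{-s_*}$ in $R$ is
\begin{equation}\label{lead}
-\frac12\sum_{e=(1,i,s_*)\in S}c_e\,\alpha^i.
\end{equation}

We prove (iv). Suppose that a set $S$ of hits is not transversal, and take $c$ as above. By algebraic independence, any minor of the augmented matrix of the system $g_e=0$ which vanishes at $\theta$ vanishes identically. So the ranks of the matrix and of the augmented matrix are constant near $\theta$, and the system remains solvable there. Hence $R$ vanishes near $(1,\mathbf 1)$, and therefore identically. But \eqref{lead} is a nonzero Laurent polynomial. This contradiction shows that $K_L=1$ for all $L$.

We prove (iii). By Proposition~\ref{prop:chain}, we can fix $L$ such that every $L$-triangular tent lattice with slope in $[\beta_0,2]$ has small complexity. Since $\xi_e^{\beta\phi}=\beta^s\xi_e^\phi$, the existence of a relation with $c_{e_*}\ne0$ depends on the pattern but not on $\beta$. For each pattern which has a unique latest element $e_*$ and such a relation, choose one relation for $\theta=\phi$, with coefficients in $\bQ(\phi)$. If \eqref{bad} can be solved for this pattern at slope $\beta$, then $R(\beta,\mathbf 1)=0$. By \eqref{lead}, the coefficient of $t^{-s_*}$ in $R(t,\mathbf 1)$ is $-c_{e_*}/2\ne0$. So each of the finitely many patterns excludes only finitely many slopes, and these are algebraic over $\bQ(\phi)$.
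\end{proof}

\end{document}
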